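# Long gaps in sieved sets: the exponent 1/e, and a full logarithm in higher dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y_f(x)$ be the largest number of consecutive values of a polynomial $f$ that all have a prime factor at most $x$. For every irreducible $f$ we prove $Y_f(x)\ge x(\log x)^{1/e-o(1)}$. The best previous exponent for nonlinear $f$ was about $1/835$, and $1/e$ is the value that Ford, Konyagin, Maynard, Pomerance and Tao named as the apparent limit of methods of their type. For every bounded sieve of dimension $\kappa>1$ we find gaps of length $x(\log x)^{\kappa-o(1)}$, a full logarithm beyond the known bound. If $f$ has $\kappa\ge2$ distinct irreducible factors, $r$ of them linear, the exponent rises to $\kappa+r$.

## 1. Introduction

A *sieving system* assigns to each prime $p$ a set $I_p\subset\mathbb Z/p\mathbb Z$ of size $\nu_p\le\min(B,p-1)$, where $B$ is fixed. For a set $\mathcal P$ of primes put
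$$\sigma(\mathcal P)=\prod_{p\in\mathcal P}(1-\nu_p/p),$$
and write $\sigma(t)$ for the product over $p\le t$. The system has *dimension* $\kappa$ if $\sigma(t)\sim C(\log t)^{-\kappa}$ for some $C>0$. As in [4], we always assume that the primes with $I_p\neq\emptyset$ have a relative density $\rho>0$. Let $Y(x)$ be the largest number of consecutive integers each of which lies in $I_p$ for some $p\le x$.

The main example is a nonconstant $f\in\mathbb Z[X]$ with no fixed prime divisor, where $I_p$ is the set of roots of $f$ modulo $p$. We then write $Y_f$ for $Y$. By the prime ideal theorem and Chebotarev's theorem, $\kappa$ is the number of distinct irreducible factors of $f$, the density $\rho$ exists and is positive, and $\sum_{p\le t}\nu_p\sim\kappa t/\log t$. If $f$ has a fixed prime divisor, our lower bounds hold trivially.

### Previous results

Extending work of Erdős, Pillai and Brauer, Sanna and Szikszai [14] considered quadratic and cubic $f$. They showed that for every large $k$ there are $k$ consecutive values of $f$ none of which is coprime to all the others. Ford, Konyagin, Maynard, Pomerance and Tao [4] extended this to all degrees by proving $Y_f(x)/x\to\infty$. The growth of $Y(x)$ is thus the quantitative form of the problem. To our knowledge, the best bounds were as follows.

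* **Dimension one.** The corrected theorem of [4] gives $Y(x)\ge x(\log x)^{C(\rho)-o(1)}$. Here $C(1)=1/834.1\ldots$, $C(1/2)\approx1/325565$, and $C(\rho)\sim\frac12e^{-6/\rho}$ as $\rho\to0$. Ford and Gabdullin [2] obtained the exponent $C(1)$ for every irreducible polynomial. The authors of [4] remark that "the limit of our type of method appears to be an exponent $1/e$".
* **Dimension $\kappa>1$.** A simple averaging argument gives $Y(x)\gg x(\log x)^{\kappa-1}$. In [4, §1.1], a gain of a small power of the logarithm is mentioned as a possibility for the twin prime sieve. If $f$ has $r$ distinct linear factors, the Erdős–Rankin method gives $Y_f(x)\ge x(\log x)^{\kappa+r-1-o(1)}$; compare [8].
* **The case $f=X$.** This is Jacobsthal's problem. The record is $Y_X(x)\gg x\log x/\log\log\log x$ (see [6], and [5] for a survey). Maier and Pomerance [11] conjectured that $Y_X(x)=x(\log x)^{2+o(1)}$.

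### New results

**Theorem 1.** (a) Every system of dimension one satisfies $Y(x)\ge x(\log x)^{\exp(-1/\rho)-o(1)}$.

(b) Every irreducible $f$ satisfies $Y_f(x)\ge x(\log x)^{1/e-o(1)}$.

**Theorem 2.** Every system of dimension $\kappa>1$ satisfies
$$Y(x)\gg \frac{x(\log x)^{\kappa}}{\log\log x}.$$

**Theorem 3.** If $f$ has $\kappa\ge2$ distinct irreducible factors, $r$ of them linear, then
$$Y_f(x)\gg \frac{x(\log x)^{\kappa+r}}{(\log\log x)^{2\kappa+1}}.$$

For the twin prime sieve $f=X(X+2)$, the exponent rises from $3$ to $4$. In the excluded case $\kappa=r=1$, the exponent $\kappa+r$ would be exactly the one conjectured by Maier and Pomerance.

Heuristically, the exponent in Theorem 2 is best possible for systems without special structure. An interval of length $y$ should be completely sifted with probability about $e^{-y\sigma(x)}$, and the period is only $e^{O(x)}$. We do not prove upper bounds.

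**Corollary.** Let $f\in\mathbb Z[X]$ be nonconstant and $0<\delta<1/e$. For every large $k$ there are infinitely many $n$ such that each of $f(n+1),\dots,f(n+k)$ shares a prime factor with at least $(\log k)^\delta-2$ of the others. If $\kappa\ge2$, this holds for every $\delta<\kappa+r$.

To see this, take $x=k/(\log k)^\delta$. Then $Y_f(x)\ge k$, and each class modulo a prime $p\le x$ meets $[1,k]$ at least $\lfloor k/x\rfloor$ times.

The threshold for $k$ must depend on $f$ even for irreducible quadratics, a point left open in [14]. Take $M=(k^2+4)!$ and $f=(MX+1)^2+M^2$. A prime dividing both $f(n)$ and $f(n+h)$ divides $h(h^2+4)$ but not $M$. So any $k$ consecutive values of $f$ are pairwise coprime.

Our theorems concern small prime factors. They do not improve the record for $f=X$. Nor do they improve the runs of $\gg\log X\log\log X$ merely composite values found by Radomskii [13], who follows [12] in using primes far larger than $x$.

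### Method

Section 2 proves a covering theorem which says that a random sieve by $\mathcal P$ multiplies the covering power of the other primes by $1/\sigma(\mathcal P)$, with no loss in the constant. It uses the inverse-probability weights of [3, 4] and a form of the Rödl nibble. Theorems 2 and 3 follow on cutting residue classes into blocks, a device also used in [6].

Theorem 1 needs more. We must make progressions of length $H$ avoid the sieve for essentially all primes above $H^{1+\varepsilon}$, whereas [2, 4] start above $H^6$. We must do this simultaneously for all the classes of $I_q$, whose relative positions are unknown. Sections 4 and 5 achieve this with smoothed weights and high moments.

### Conventions

Throughout, $x$ is large, $\ell=\log x$ and $L=\log\ell$. The letters $p,q$ denote primes. Implied constants may depend on the system and on all fixed parameters.

Given a *shift* $b_p\in\mathbb Z/p\mathbb Z$, we say that $p$ *covers* $n$ if $n+b_p\in I_p$. By the Chinese remainder theorem, $Y(x)\ge y$ if the primes $p\le x$ can cover the integers of $[1,y]$. The primes in $(x/2,x]$ can cover any $o(x/\ell)$ integers, one at a time. It therefore suffices to cover all but $o(x/\ell)$ of these integers using the primes $p\le x/2$.

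## 2. A covering theorem

Fix $A\ge1$. Let $y$ and $K$ be integers with $x\le y\le x\ell^A$ and $1\le K\le\ell$, and put
$$\eta=\ell^{-A-10},\qquad W=\ell^{2A+24}.$$
The estimates of this section depend on the system only through $B$.

Let $V\subset[1,y]$ be a set of integers and $\mathcal Q$ a set of primes up to $x$. A *weighting* on $V$ gives, for each $q\in\mathcal Q$, nonnegative weights $\mu_q(E)$ with sum at most $1$. Here $E$ ranges over *blocks*, meaning subsets of $V$ of size at most $K$ that $q$ can cover with one shift. The *degree* of $v\in V$ is $\sum_q\sum_{E\ni v}\mu_q(E)$. The weighting is *$\Delta$-sparse* if
$$\sum_{E\ni v}\mu_q(E)\le\Delta\quad\text{for all }q,v,\qquad \sum_q\sum_{E\ni v,v'}\mu_q(E)\le\Delta\quad\text{for all }v\ne v'.$$
If all degrees are at least $d$, we can make them exactly $d$ by deleting each vertex from a block with a suitable probability. This *thinning* preserves sparseness.

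**Lemma 4.** Let $\mu$ be a $\Delta$-sparse weighting on $V$ with all degrees at least $d$. Let $\Gamma$ be a graph on $V$ of maximum degree at most $D-1$. Let $0<\pi\le\min(1,d)$, and let $S\subset V$ be a random set such that
$$\mathbb P(T\subset S)=(1+O(\eta))\pi^{|T|}\tag{1}$$
for all $\Gamma$-independent $T$ with $|T|\le2K$. Suppose that $KD\Delta\pi^{-2K}\le\eta\min(1,d)$.

Then, with probability $1-o(1)$, there is a set $V'\subset S$ with $|S\setminus V'|\le x/\ell^3$ that carries a $\Delta\pi^{-K}$-sparse weighting, indexed by $\mathcal Q$, with all degrees at least $(1-4/\ell)d/\pi$.

*Proof.* Thin so that all degrees equal $d$, and then discard the blocks that are not independent. This lowers the sum of the degrees by at most $K|V|D\Delta\le\eta d|V|$. So all but $\eta\ell y$ vertices retain a degree $d_v\ge(1-1/\ell)d$. For the remaining blocks set
$$\tilde\mu_q(E)=\mu_q(E)\,\pi^{-|E|}\,1_{E\subset S}.$$
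Let $Z_q$ be the total mass of $\tilde\mu_q$, and let $\tilde d_v$ be the degree of $v$ under $\tilde\mu$.

Condition on $v\in S$. Then $\tilde d_v$ has mean $(1+O(\eta))d_v/\pi$. In its second moment, a pair of blocks with $E\cap E'=\{v\}$ and $E\cup E'$ independent contributes $(1+O(\eta))\pi^{-2}$ times the product of its weights. In any other pair, $E'$ contains a vertex $v'\ne v$ of the closed neighbourhood of $E$. There are at most $KD$ such vertices, so these pairs contribute at most $d\cdot KD\Delta\pi^{-2K}\le\eta d^2$.

The variance is therefore $O(\eta d^2/\pi^2)$. If $d_v\ge(1-1/\ell)d$, Chebyshev's inequality gives $\tilde d_v\ge(1-2/\ell)d/\pi$ with conditional probability $1-O(\eta\ell^2)$.

The same computation without conditioning, using the first sparseness condition, gives $\mathbb EZ_q\le1+O(\eta)$ and $\operatorname{Var}Z_q\ll\eta$. Hence
$$\mathbb E\,Z_q1_{Z_q>1+1/\ell}\ll\eta\ell^2.$$
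Set $\tilde\mu_q=0$ whenever $Z_q>1+1/\ell$. The expected loss in the sum of the degrees is $O(\eta\ell^2Kx)$. Since $d\ge\pi$, the expected number of vertices losing more than $d/(\pi\ell)$ is $O(\eta\ell^4x)$.

In all, the expected number of exceptional vertices of $S$ is $O(\eta\ell^4y)=O(x/\ell^6)$. By Markov's inequality there are at most $x/\ell^3$ of them with probability $1-o(1)$. Remove them from $S$ and from all blocks, and divide the weights by $1+1/\ell$. ∎

**Lemma 5.** Let $\mathcal P$ be a set of primes in $(W,x]$. Choose their shifts independently and uniformly, and let $S$ be the uncovered part of $[1,y]$. Then (1) holds with $\pi=\sigma(\mathcal P)$, for a graph $\Gamma$ of maximum degree at most $x^{9/10}$.

*Proof.* For $P=x/2^i\ge W/2$ with $i\ge1$, let $N_P(n)$ count the primes $p\in(P,2P]$ with $n\bmod p\in I_p-I_p$. Put $k=\lfloor\log y/\log(2P)\rfloor\ge1$. Then $P^k\ge y^{1/3}$ and $\sqrt P\ge2k$. A product of $k$ primes from $(P,2P]$ is at most $y$, so
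$$\sum_{|n|\le y}\binom{N_P(n)}k\le \frac{4yB^{2k}}{k!}.$$
The number of $|n|\le y$ with $N_P(n)>\sqrt P$ is thus at most
$$4y(2B^2/\sqrt P)^k\le4yP^{-k/3}\le4y^{8/9}.$$
Join two distinct integers in $\Gamma$ if their difference is such an $n$ for some $P$. The maximum degree is $O(\ell y^{8/9})\le x^{9/10}$.

Now let $T$ be independent with $|T|\le 2K$. We have $\mathbb P(T\subset S)=\prod_{p\in\mathcal P}(1-|I_p-T|/p)$. Also $\nu_p|T|-|I_p-T|$ lies between $0$ and $B$ times the number of pairs in $T$ with difference in $I_p-I_p$. Therefore
$$\left|\log\frac{\mathbb P(T\subset S)}{\sigma(\mathcal P)^{|T|}}\right|\ll K^2\Big(\frac1W+\sum_PP^{-1/2}\Big)\ll\ell^2W^{-1/2}=\eta.\qquad∎$$

**Proposition 6.** Fix $0<\varepsilon\le1$, and let $K=\lfloor c\ell/L\rfloor$ with $c=c(A,\varepsilon)>0$ small enough. Let $\mathcal P\subset(W,x]$ and $\mathcal Q\subset[2,x]$ be disjoint sets of primes, with $\sigma(\mathcal P)\ge\ell^{-A}$. Suppose that $V$ carries an $x^{-0.99}$-sparse weighting, indexed by $\mathcal Q$, with all degrees at least $(1+\varepsilon)\sigma(\mathcal P)$. Then $\mathcal P\cup\mathcal Q$ can cover all but $x/\ell^2$ elements of $V$.

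*Proof.* We apply Lemma 4 repeatedly, and check its numerical hypothesis at the end. Put $\theta_i=(\varepsilon/2)(1+\varepsilon/6)^{i-1}$.

Lemmas 4 and 5 first give shifts for $\mathcal P$. After we set aside at most $x/\ell^3$ vertices, the uncovered vertices carry a weighting with degrees at least $1+\theta_1$.

Suppose the current weighting is $\Delta$-sparse with $\Delta\le x^{-0.98}$, and has degrees at least $1+\theta$, where $\theta=\theta_i<(A+3)L$. Split the unused primes of $\mathcal Q$ into two parts, putting each in the first part independently with probability $\theta/(1+\theta)$. By Chernoff's inequality, some split gives every vertex degree at least $\theta'=(1-1/\ell)\theta$ in the first part and at least $1-1/\ell$ in the second.

Thin the first part to degree exactly $\theta'$. For each of its primes $q$, independently select a block with probabilities $\mu_q(E)$, selecting nothing with the remaining probability. Let $q$ cover the selected block, and let $S$ be the set of vertices in no selected block.

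For $|T|\le2K$, let $a_q$ be the probability that the block of $q$ meets $T$. Then $a_q\le2K\Delta$ and $\sum_qa_q=\theta'|T|+O(K^2\Delta)$. So (1) holds with $\pi=e^{-\theta'}$ and the empty graph. Apply Lemma 4 to the second part. After setting aside at most $x/\ell^3$ more vertices, we obtain degrees at least
$$(1-o(1))e^\theta\ge(1-o(1))\big(1+(1+\varepsilon/4)\theta\big)\ge1+\theta_{i+1}.$$

After $O(\log L)$ rounds we reach $\theta_i\ge(A+3)L$. Now select blocks independently for all remaining primes. On average this leaves at most $ye^{-(A+3)L}\le x/\ell^3$ vertices. In total, $O(x\ell^{-3}\log L)$ elements of $V$ stay uncovered.

It remains to check sparseness. The $\theta_i$ used in the rounds sum to $O(L)$. So the product $\Pi$ of all the values of $\pi$, including $\sigma(\mathcal P)$, is at least $\ell^{-C}$ with $C=C(A,\varepsilon)$. Choose $c$ so that $\Pi^{-2K}\le x^{0.01}$. Every application of Lemma 4 then has $\Delta\pi^{-2K}\le x^{-0.98}$, $D\le x^{0.9}+1$ and $d\ge\ell^{-A}$, which suffices. ∎

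## 3. Dimension greater than one

**Lemma 7.** Let $\mathcal P\subset(W,x/4]$ be a set of primes with $\ell^{-A}\le\sigma(\mathcal P)=o(1/\ell)$. If $c'>0$ is a small enough constant, then any $V\subset[1,y]$ with $\sigma(\mathcal P)|V|\le c'x/L$ can be covered by $\mathcal P$ and the primes in $(x/4,x]$.

*Proof.* Take $K$ from Proposition 6 with $\varepsilon=1$. Let $\mathcal Q$ consist of the primes $q\in(x/4,x/2]$ with $I_q\ne\emptyset$, so that $|\mathcal Q|\gg x/\ell$.

For each $q\in\mathcal Q$, cut the part of $V$ in each class modulo $q$ into blocks of size $K$ and at most one smaller block. This gives at most $M=|V|/K+x$ blocks, and we give each the weight $1/M$. Two distinct elements of $V$ are congruent modulo at most one $q\in\mathcal Q$, so the weighting is $1/x$-sparse.

Every degree equals $|\mathcal Q|/M$. For small $c'$ we have
$$\sigma(\mathcal P)M\le \frac{c'x}{LK}+o(x/\ell)\le\frac{|\mathcal Q|}2.$$
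Apply Proposition 6, and cover what is left with the primes in $(x/2,x]$. ∎

*Proof of Theorem 2.* Take $A=\kappa$ and $y=\lfloor c''x\ell^\kappa/L\rfloor$ with $c''>0$ small. By averaging, some shifts for the primes $p\le W$ leave an uncovered set $V\subset[1,y]$ with $|V|\le\sigma(W)y$. Let $\mathcal P$ consist of all primes in $(W,x/4]$. Then $\sigma(\mathcal P)\asymp(L/\ell)^\kappa=o(1/\ell)$ and
$$\sigma(\mathcal P)|V|\le\sigma(x/4)y\ll c''x/L.$$
Lemma 7 applies. ∎

*Proof of Theorem 3.* Take $A=\kappa+r$, $y=\lfloor c''x\ell^{\kappa+r}/L^{2\kappa+1}\rfloor$ and $z=x^{1/L}$. Following Erdős and Rankin, put $b_p=0$ for $p\le W$ and for $z<p\le x/4$. Let $V\subset[1,y]$ be the uncovered set, and let $g_1,\dots,g_r\in\mathbb Z[X]$ be the distinct primitive linear factors of $f$.

If $n\in V$, then each $|g_i(n)|$ is either $z$-smooth or prime. Indeed, a prime factor above $z$ must exceed $x/4$. Its cofactor is then $O(y/x)<W$, and so equals $1$.

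Since $\log y/\log z\sim L$, de Bruijn's estimate [1] shows that there are at most $y\exp(-(1+o(1))L\log L)$ integers of size $O(y)$ that are $z$-smooth. By the standard upper bound sieve [7], there are $O(y/\ell^r)$ values $n\le y$ for which all the $|g_i(n)|$ are prime. Hence $|V|\ll y/\ell^r$.

Let $\mathcal P$ consist of the primes in $(W,z]$. Then $\sigma(\mathcal P)\asymp(L^2/\ell)^\kappa=o(1/\ell)$ and $\sigma(\mathcal P)|V|\ll c''x/L$. Lemma 7 applies. ∎

*Remark.* Run this proof for $f=X$ with $A=2$, but enlarge $I_p$ to $\{0,2\}$ for $W<p\le\exp(L^4)$. Then $\sigma(\mathcal P)\asymp1/(\ell L)$, and we may take $y\gg x\ell^2$. So the Maier–Pomerance length $x(\log x)^2$ is attained, up to a constant, if just the primes below $\exp((\log\log x)^4)$ are allowed a second class.

## 4. Dimension one

We prove the following more general statement.

**Theorem 8.** Suppose that a system of dimension one has subsets $J_p\subset I_p$ such that $\sum_{p\le t}|J_p|\sim\alpha t/\log t$ with $\alpha>0$, and
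$$\#\{p:\ n\bmod p\in J_p-J_p\}\ll(\log3|n|)^{O(1)}\qquad(n\ne0).\tag{2}$$
Then $Y(x)\ge x(\log x)^{\exp(-1/\alpha)-o(1)}$.

For Theorem 1(a), let $J_p$ be a single element of each nonempty $I_p$. Then $\alpha=\rho$, and the primes counted in (2) divide $n$.

For Theorem 1(b), take $J_p=I_p$, so that $\alpha=1$. As in [2, 14], the primes counted in (2) divide the resultant of $f(X)$ and $f(X+n)$. This is an integer of size $O(|n|^{(\deg f)^2})$, and it is nonzero because $f$ is irreducible.

### 4.1. Scales

Fix $0<\delta<e^{-1/\alpha}$, and then $0<\varepsilon<1/2$ with
$$(1-\varepsilon)\,\alpha\log\frac{1-\varepsilon}{\delta}>(1+\varepsilon)^3.\tag{3}$$
Take $A=1$, so that $W=\ell^{26}$, and let $y=\lceil x\ell^\delta\rceil$.

A *scale* is a number $Q=x/2^i$, with $i\ge2$, for which $H=\lceil y/Q\rceil\le\ell^{1-\varepsilon}$. There are $O(L)$ scales, and each has $H\ge\ell^\delta$ and $Q>x/\ell$. For now we fix one scale; all estimates are uniform in it. Put $w=H^{1+\varepsilon}$. We will often use the bound $\sum_{w<p\le W}1/p\ll1$.

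Identify $J_q$ with a set of integers in $[0,q)$. Let $\omega=(q,a)$ be a random pair with $Q<q\le2Q$ and $a\in J_q$, chosen with probability proportional to $1/q$. By partial summation, the normalising sum is
$$\sum_{Q<q\le2Q}\frac{|J_q|}q\sim\frac{\alpha\log2}{\ell}.\tag{4}$$
In particular, each $q$ has probability $O(\ell/Q)$. Put
$$N_q=\{a-a'+hq:\ a,a'\in J_q,\ |h|\le4H\}\setminus\{0\}.$$
This set has $O(H)$ elements, all in $[-20y,20y]$. By (2), each integer lies in at most $\ell^{O(1)}$ of the sets $N_q$.

**Lemma 9.** For $w<p\le W$, let $g_p:\mathbb Z/p\mathbb Z\to\mathbb C$ satisfy $|g_p|\ll1$, and suppose that the means of $g_p$ and of $|g_p|^2$ are $O(1/p)$. Put $Z(n)=\sum_pg_p(n)/p$. Then $Z(n)\ll1$ for all $n$. Moreover, with probability $1-O(e^{-L^3/2})$ over $\omega$,
$$\max_{n\in N_q}|Z(n)|\ll L^3/w.$$

*Proof.* The first claim is clear. For the second, we may assume that the $g_p$ are real. We may also assume that they have mean zero, since subtracting the means changes $Z$ by $O(1/w)$.

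If the residues $n\bmod p$ were independent and uniform, $wZ$ would be a sum of bounded independent variables with mean zero and total variance $O(w^2\sum_{p>w}p^{-3})=O(1)$. In that model $\mathbb Ee^{\pm wZ}\ll1$, so $\mathbb EZ^k\ll(k/w)^k$ for even $k$.

Take an even $k\in[L^3,L^3+2]$. Each term in the expansion of $Z(n)^k$ has period at most $W^k=x^{o(1)}$. So the mean of $Z(n)^k$ over $|n|\le20y$ differs from the model mean by at most $x^{-1+o(1)}\le w^{-k}$. It follows that $|Z(n)|>ek/w$ for only $O(ye^{-k})$ of these $n$. The probability that $N_q$ contains one of them is at most $\ell^{O(1)}e^{-k}$. ∎

We first use the lemma to remove primes modulo which the sets $N_q$ are concentrated. Let
$$s_p=\max_{b\bmod p}\ \mathbb P_\omega(\text{some }n\in N_q\text{ has }n\equiv b\bmod p).$$
Take $g_p$ to be the indicator of a maximising class. Lemma 9 gives
$$\sum_{w<p\le W}\frac{s_p}p\le\mathbb E_\omega\sum_{n\in N_q}Z(n)\ll H^{-\varepsilon}L^3.$$
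Let $\mathcal M$ be the set of primes $p\in(w,W]$ with $s_p\le H^{-\varepsilon/2}$. The omitted primes have $\sum1/p=o(1)$, so
$$\sigma(\mathcal M)\sim\frac{(1+\varepsilon)\log H}{\log W}.\tag{5}$$

### 4.2. The weights

Let $\tau(h)=\min(1,\max(0,2-|h|/H))$. This is a trapezoid, equal to $1$ for $|h|\le H$ and to $0$ for $|h|\ge2H$. For $p\in\mathcal M$ and $b\in\mathbb Z/p\mathbb Z$ put
$$\psi_{p,q}(b)=\sum_{a\in J_q}\sum_{h\in\mathbb Z}\tau(h)\,1_{b+a+hq\in I_p},\qquad \phi_{p,q}=\max(0,1-\psi_{p,q}).$$
The mean $m_{p,q}$ of $\phi_{p,q}$ is $1-O(H/p)$. Given shifts $b_p$ for $p\le W$, define, for integers $0\le t<q$,
$$\Lambda_q(t)=\prod_{p\in\mathcal M}\frac{\phi_{p,q}(b_p+t)}{m_{p,q}}.$$
Then $0\le\Lambda_q(t)\le e^{O(H)}=x^{o(1)}$.

**Lemma 10.** Uniformly in $q$ and in the shifts, $\frac1q\sum_t\Lambda_q(t)\le1+o(1)$.

*Proof.* Write $\chi_p(t)=1-\phi_{p,q}(b_p+t)\in[0,1]$, and take an even $k\sim\ell^{1-\varepsilon/2}$. By Bonferroni's inequality,
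$$\prod_p(1-\chi_p(t))\le\sum_{|S|\le k}(-1)^{|S|}\prod_{p\in S}\chi_p(t).$$
Average over $t$. By the Chinese remainder theorem, we may replace each $\chi_p$ by its mean $1-m_{p,q}$, with total error $O(W^{2k}/q)\le x^{-1/2}$. The opposite Bonferroni inequality then bounds the average by
$$\prod_pm_{p,q}+\frac{O(H)^{k+1}}{(k+1)!}+x^{-1/2}.$$
The first term is at least $e^{-O(H)}$, and the other two are negligible in comparison. ∎

For $v\in[1,y]$ and $\omega=(q,a)$, there is a unique $t_\omega\in[0,q)$ such that $v=t_\omega+a+hq$ for some integer $h$. This $h$ satisfies $|h|\le H$. The following estimate is proved in Section 5.

**Proposition 11.** Choose the shifts $b_p$, $p\le W$, independently and uniformly. Fix $v\in[1,y]$, and condition on no $p\le W$ covering $v$. Then, with probability $1-O(\ell^{-2})$,
$$\mathbb E_\omega\Lambda_q(t_\omega)\ge\frac{1-\varepsilon}{\sigma(\mathcal M)}.\tag{6}$$

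### 4.3. Proof of Theorem 8

By Proposition 11, we can fix shifts for $p\le W$ so that (6) holds at every scale for all but $O(yL/\ell^2)=o(x/\ell)$ of the uncovered $v\in[1,y]$. Let $V$ be the set of uncovered $v$ for which it holds at every scale.

Let $\mathcal Q$ consist of the primes $q\in(Q,2Q]$ with $J_q\ne\emptyset$, over all scales $Q$. Thus $\mathcal Q\subset(x/\ell,x/2]$. Let $\mathcal P$ consist of the primes in $(W,x/\ell]$, so that $\sigma(\mathcal P)\sim(\log W)/\ell$.

For $q\in\mathcal Q$ and $0\le t<q$, give the block
$$\{v\in V:\ (v-t)\bmod q\in J_q\}$$
the weight $\Lambda_q(t)/((1+\varepsilon)q)$, adding weights when blocks coincide. The block has $O(\ell^{1-\varepsilon})\le K$ elements, with $K$ as in Proposition 6. By Lemma 10, this defines a weighting. It is $x^{-0.99}$-sparse by (2) and the bound $\Lambda_q\le x^{o(1)}$.

By (4), (5) and (6), each $v\in V$ has degree at least
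$$(1-o(1))\,\frac{(1-\varepsilon)\alpha}{(1+\varepsilon)^2}\cdot\frac{\log W}{\ell}\sum_Q\frac{\log2}{\log H}.$$
As $Q$ runs through the scales, $\log H$ runs from $\delta L+O(1)$ to $(1-\varepsilon)L+O(1)$ in steps of $\log2+o(1)$. So the sum is $\log((1-\varepsilon)/\delta)+o(1)$. By (3), the degree is at least $(1+\varepsilon)\sigma(\mathcal P)$.

Proposition 6 now covers all but $x/\ell^2$ elements of $V$. The primes in $(x/2,x]$ cover everything that remains, so $Y(x)\ge y$. ∎

## 5. Proof of Proposition 11

### 5.1. A moment inequality

We use a tensorised form of Rosenthal's inequality, of the kind that underlies hypercontractivity for global functions [9, 10]. We include the short proof.

Let $F$ be a function of finitely many independent, finitely valued variables $\beta_p$. Write $F=\sum_TF_T$, where $F_T$ depends only on $\beta_T=(\beta_p)_{p\in T}$ and has mean zero in each of these variables.

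**Lemma 12.** If $R\ge2$ is even and $\lambda=2^R$, then
$$\mathbb E|F|^R\le\sum_S\mathbb E_{\beta_S}\Big(\mathbb E_{\beta_{S^c}}\Big|\sum_{T\supseteq S}\lambda^{|T|}F_T\Big|^2\Big)^{R/2}.\tag{7}$$

*Proof.* We allow $F$ to take values in a real Hilbert space, and induct on the number of variables. With no variables there is nothing to prove.

Fix all variables but the first, and write $F=a+U$ with $a=\mathbb E_1F$. Expand $(|a|^2+2\langle a,U\rangle+|U|^2)^{R/2}$. The term linear in $U$ has mean zero, and the terms of degree $i\ge2$ in $U$ total at most $\binom Ri|a|^{R-i}|U|^i$. Hence
$$\begin{aligned}\mathbb E_1|F|^R&\le|a|^R+2^R\big(|a|^{R-2}\mathbb E_1|U|^2+\mathbb E_1|U|^R\big)\\&\le\big(\mathbb E_1|a+\lambda U|^2\big)^{R/2}+\mathbb E_1|\lambda U|^R.\end{aligned}$$
Now average over the other variables. For the first term, apply the induction hypothesis to $a+\lambda U$, viewed as taking values in the $L^2$ space of the first variable. This gives the sets $S$ that omit the first variable. For the second term, apply it to $\lambda U$ with the first variable fixed. This gives the remaining sets $S$. ∎

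### 5.2. Basic estimates

From now on, $p$ ranges over $\mathcal M$. Put $\beta_p=b_p+v$. Under our conditioning the $\beta_p$ are independent, and $\beta_p$ is uniform on $G_p=(\mathbb Z/p\mathbb Z)\setminus I_p$. Write
$$\psi_p^\omega(\beta)=\psi_{p,q}(\beta-v+t_\omega)=\sum_{n\in\mathbb Z}\tau_\omega(n)\,1_{\beta+n\in I_p},\qquad\phi_p^\omega=\max(0,1-\psi^\omega_p).$$
Here $\tau_\omega(n)=\tau(h)$ if $v+n=t_\omega+a'+hq$ with $a'\in J_q$, and $\tau_\omega(n)=0$ otherwise. We have $\tau_\omega(0)=1$. Every nonzero difference of two points in the support of $\tau_\omega$ lies in $N_q$. In particular, the support lies in $N_q\cup\{0\}$.

The function $\phi_p^\omega$ vanishes on $I_p$. Its mean on $G_p$ is $m'=m_{p,q}/(1-\nu_p/p)=1-O(H/p)$. Put
$$u_p^\omega=\phi_p^\omega/m'-1+1_{I_p}.$$
This function vanishes on $I_p$, has mean zero, and satisfies
$$|u_p^\omega|\le1,\qquad|u_p^\omega|\ll H/p+\psi_p^\omega.\tag{8}$$
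With $u_T^\omega=\prod_{p\in T}u_p^\omega(\beta_p)$, we have
$$F:=\sigma(\mathcal M)\,\mathbb E_\omega\Lambda_q(t_\omega)-1=\sum_{T\ne\emptyset}F_T,\qquad F_T=\mathbb E_\omega u_T^\omega.$$
By Markov's inequality, it suffices to prove $\mathbb EF^R\ll\ell^{-2}$ for some fixed even $R$.

**Fourier coefficients.** Write $\hat g(\xi)=p^{-1}\sum_\beta g(\beta)e^{-2\pi i\beta\xi/p}$. As a function of $h\bmod p$, $\psi_p^\omega(qh)$ is a sum of at most $B^2$ translates of $\tau$. Hence both $\psi_p^\omega(qh)$ and $1-\phi_p^\omega(qh)$ are supported on $O(H)$ points. Both are restrictions of continuous piecewise linear functions with $O(1)$ pieces and slopes $O(1/H)$.

Summing by parts twice shows that, for $g=\psi_p^\omega$, $1-\phi_p^\omega$ or $u_p^\omega$,
$$|\hat g(\xi)|\le\frac{M_p(q\xi)}p,\qquad M_p(s)=C_1\Big(1+\frac H{(1+H\|s/p\|)^2}\Big).\tag{9}$$
Here $C_1$ is a constant and $\|\cdot\|$ is the distance to the nearest integer. We have $M_p\ll H$, and the mean of $M_p$, over all residues or over the nonzero ones, is at most a constant $C_2\ge1$. The majorant in (9) depends only on $q\bmod p$, and not on the positions of the elements of $J_q$.

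**Averaging over $q$.** Let $S\subset\mathcal M$ with $|S|\le\ell^{1-\varepsilon/2}$, and put $P_S=\prod_{p\in S}p=x^{o(1)}$. By the Brun–Titchmarsh inequality, each reduced class modulo $P_S$ contains $q$ with probability $O(1/\varphi(P_S))$. So, for nonnegative functions $g_p$,
$$\mathbb E_\omega\prod_{p\in S}g_p(q)\ll\prod_{p\in S}\Big(\frac1{p-1}\sum_{s\ne0}g_p(s)\Big).\tag{10}$$
The same holds for a fixed number $j$ of independent copies $q_1,\dots,q_j$ of $q$.

Suppose that the functions $\gamma_p\ge0$ on $((\mathbb Z/p\mathbb Z)^\times)^j$ have supremum $O(H/p)$ and mean $O(1/p)$. Then
$$\mathbb E\prod_p\big(1+\gamma_p(q_1,\dots,q_j)\big)\ll1.\tag{11}$$
Indeed, expand the product. The sets of size at most $\ell^{1-\varepsilon/2}$ contribute $\ll\prod_p(1+O(1/p))\ll1$ by (10). The larger sets contribute at most $\sum_{k>\ell^{1-\varepsilon/2}}O(H)^k/k!\ll1$.

**A second moment bound.** By Parseval's identity and (9),
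$$\big|\mathbb E_{\beta_p}u_p^\omega u_p^{\omega'}\big|\le\gamma_p(q,q'):=\frac2{p^2}\sum_{\xi\ne0}M_p(q\xi)M_p(q'\xi).$$
This $\gamma_p$ has supremum $O(H/p)$ and mean $O(1/p)$. For fixed $\lambda$, any $\mathcal M'\subset\mathcal M$ and any function $c(\omega)$, the Cauchy–Schwarz inequality and (11) give
$$\begin{aligned}\mathbb E_\beta\Big|\mathbb E_\omega\, c(\omega)\prod_{p\in\mathcal M'}(1+\lambda u_p^\omega)\Big|^2&\le\mathbb E_{\omega,\omega'}|c(\omega)c(\omega')|\prod_p(1+\lambda^2\gamma_p)\\&\ll\mathbb E_\omega|c(\omega)|^2.\end{aligned}\tag{12}$$

Put $j=\lceil1+1/\varepsilon\rceil$. Fix an even $R$ with $\delta\varepsilon(R/2-j)\ge4$, and let $\lambda=2^R$. We now estimate the right side of (7).

### 5.3. The terms with $S\ne\emptyset$

For these terms,
$$\sum_{T\supseteq S}\lambda^{|T|}F_T=\lambda^{|S|}\,\mathbb E_\omega\, u_S^\omega\prod_{p\notin S}(1+\lambda u_p^\omega).$$
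Let $a_S(\beta_S)=\mathbb E_\omega|u_S^\omega|$. By (12) and $|u_S^\omega|\le1$, the term of (7) indexed by $S$ is $\ll\lambda^{R|S|}\,\mathbb E\,a_S^{R/2}$.

If $\beta\in G_p$ and $\psi_p^\omega(\beta)>0$, then some $n\in N_q$ lies in $I_p-\beta$ modulo $p$. For fixed $\beta$, this has probability at most $Bs_p$. By (8) and the definition of $\mathcal M$, we get $a_S\ll H^{-\varepsilon/2}$ at every point.

Next, (8) and (9) give
$$\mathbb E_{\beta_p}\prod_{i=1}^j|u_p^{\omega_i}|\ll\gamma'_p(q_1,\dots,q_j):=p^{-j}\sum_{\xi_1+\dots+\xi_j=0}\ \prod_{i=1}^jM_p(q_i\xi_i).$$
Bounding the last factor by $O(H)$ shows that $\gamma'_p\ll H/p$. We claim that the mean of $\gamma'_p$ is $O(1/p)$. For $k\ge1$, there are $O(p^{k-1})$ terms with exactly $k$ nonzero frequencies, and together they contribute $O(p^{-1}(H/p)^{j-k})$ to the mean. The term with all frequencies zero is $O((H/p)^j)$, which is $O(1/p)$ because $p>H^{1+\varepsilon}$. This proves the claim.

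Hence (11) gives
$$\sum_S\lambda^{R|S|}\,\mathbb E\,a_S^j\le\mathbb E\prod_p\big(1+O(\lambda^R\gamma'_p)\big)\ll1.$$
Combining this with the pointwise bound on $a_S$, the terms with $S\neq\emptyset$ total
$$\ll H^{-\frac\varepsilon2(R/2-j)}\le\ell^{-2}.\tag{13}$$

### 5.4. The term with $S=\emptyset$

By orthogonality, this term is $\Sigma^{R/2}$, where $\Sigma=\sum_{T\ne\emptyset}\lambda^{2|T|}\,\mathbb EF_T^2$. We will show that
$$\Sigma\ll H^{-\varepsilon}L^3.\tag{14}$$
Applying (12) with $c=1$ and with $e\lambda$ in place of $\lambda$ shows that the sets with $|T|>L$ contribute $O(e^{-2L})=O(\ell^{-2})$.

For the smaller sets, we expand in Fourier series at all primes of $T$ but one, and find cancellation in the sum over the remaining prime. Fix $U\subset\mathcal M$ with $|U|\le L$, and nonzero frequencies $\xi=(\xi_p)_{p\in U}$. Put
$$c(\omega)=\frac{P_U}{C_2^{|U|}}\prod_{p\in U}\hat u_p^\omega(\xi_p),\qquad \Phi_p=\mathbb E_\omega\, c(\omega)u_p^\omega\quad(p\notin U).$$
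Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ refer to the uniform probability measure on $\mathbb Z/p\mathbb Z$. We claim that, uniformly in $U$ and $\xi$,
$$\sum_{p\notin U}\|\Phi_p\|_2^2\ll H^{-\varepsilon}L^3.\tag{15}$$

By (9) and (10), we have $|c|\le e^{O(L^2)}$ and $\mathbb E_\omega|c|\ll1$, and every Fourier coefficient of $\Phi_p$ is $O(1/p)$. Hence $|\Phi_p|\ll1$ and $\|\Phi_p\|_2^2\ll1/p$. Also $\Phi_p$ has mean zero and vanishes on $I_p$, so
$$\langle u_p^\omega,\Phi_p\rangle=-\langle1-\phi_p^\omega,\Phi_p\rangle/m'.$$
By Parseval's identity and (9), both $\langle1-\phi_p^\omega,\Phi_p\rangle$ and $\langle\psi_p^\omega,\Phi_p\rangle$ are $O(1/p)$. If no element of $N_q$ lies in $I_p-I_p$ modulo $p$, then $\psi_p^\omega\le1$, and these two inner products are equal. Therefore
$$\langle u_p^\omega,\Phi_p\rangle=-\langle\psi_p^\omega,\Phi_p\rangle+O\Big(\frac H{p^2}+\frac1p\sum_{n\in N_q}1_{n\in I_p-I_p}\Big).$$

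Define
$$Z_1(n)=\sum_{p\notin U}\frac1p\sum_{b\in I_p}\overline{\Phi_p(b-n)},\qquad Z_2(n)=\sum_p\frac{1_{n\in I_p-I_p}}p.$$
Then $\sum_{p\notin U}\langle\psi_p^\omega,\Phi_p\rangle=\sum_n\tau_\omega(n)Z_1(n)$. Moreover $Z_1(0)=0$, because $\Phi_p$ vanishes on $I_p$. It follows that
$$\Big|\sum_{p\notin U}\langle u_p^\omega,\Phi_p\rangle\Big|\ll\frac Hw+\sum_{n\in N_q}\big(|Z_1(n)|+Z_2(n)\big).$$

Neither $Z_1$ nor $Z_2$ depends on $\omega$, and Lemma 9 applies to both. So the right side is always $O(H)$, and it is $O(HL^3/w)$ outside an event of probability $O(e^{-L^3/2})$. Consequently
$$\sum_{p\notin U}\|\Phi_p\|_2^2=\mathbb E_\omega\, c(\omega)\sum_{p\notin U}\langle u_p^\omega,\Phi_p\rangle\ll\frac{HL^3}w+He^{O(L^2)-L^3/2}.$$
This proves (15).

Now let $T=U\cup\{p\}$ with $p\notin U$. The function $F_T$ vanishes whenever one of its variables $\beta_{p'}$ lies in $I_{p'}$. So $\mathbb EF_T^2$ equals $\sigma(T)^{-1}\ll1$ times the mean of $F_T^2$ over all residues. Parseval's identity in the variables of $U$ gives
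$$\mathbb EF_T^2\ll\frac{C_2^{2|U|}}{P_U^2}\sum_\xi\|\Phi_p\|_2^2,$$
where $\Phi_p$ depends on $U$ and $\xi$. There are at most $P_U$ choices of $\xi$. By (15), the sets with $1\le|T|\le L$ contribute to $\Sigma$ an amount
$$\ll H^{-\varepsilon}L^3\sum_U\frac{(\lambda C_2)^{2|U|}}{P_U}\le H^{-\varepsilon}L^3\prod_p\Big(1+\frac{\lambda^2C_2^2}p\Big)\ll H^{-\varepsilon}L^3.$$
This proves (14).

Thus $\Sigma^{R/2}\ll H^{-\varepsilon R/4}\le\ell^{-2}$. Together with (13) and Lemma 12, this gives $\mathbb EF^R\ll\ell^{-2}$. Proposition 11 follows, and with it Theorems 8 and 1. ∎

## References

1. N. G. de Bruijn, *On the number of positive integers ≤ x and free of prime factors > y*, Indag. Math. 13 (1951), 50–60.
2. K. Ford and M. R. Gabdullin, *Long strings of consecutive composite values of polynomials*, Trans. Amer. Math. Soc.; arXiv:2310.20449.
3. K. Ford, B. Green, S. Konyagin, J. Maynard and T. Tao, *Long gaps between primes*, J. Amer. Math. Soc. 31 (2018), 65–105.
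4. K. Ford, S. Konyagin, J. Maynard, C. Pomerance and T. Tao, *Long gaps in sieved sets*, J. Eur. Math. Soc. 23 (2021), 667–700; corrigendum, ibid. 25 (2023); arXiv:1802.07604v4.
5. T. Freiberg, *A tyro's approach to the tilted sieve: beyond the Erdős–Rankin bound*, arXiv:2609.28253.
6. GPT-5.6 Sol, *A tilted residue-class construction for long prime-free intervals*, preprint, 2026.
7. H. Halberstam and H.-E. Richert, *Sieve Methods*, Academic Press, 1974.
8. A. B. Kalmynin and S. V. Konyagin, *A polynomial analogue of Jacobsthal function*, Izv. Math. 88 (2024), 225–235.
9. P. Keevash, N. Lifshitz, E. Long and D. Minzer, *Hypercontractivity for global functions and sharp thresholds*, J. Amer. Math. Soc. 37 (2024).
10. N. Keller, N. Lifshitz and O. Marcus, *Sharp hypercontractivity for global functions*, arXiv:2307.01356.
11. H. Maier and C. Pomerance, *Unusually large gaps between consecutive primes*, Trans. Amer. Math. Soc. 322 (1990).
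12. OpenAI, *Improved long gaps between primes*, preprint, 2026.
13. A. Radomskii, *Long intervals of consecutive composite values of polynomials*, arXiv:2610.10762.
14. C. Sanna and M. Szikszai, *A coprimality condition on consecutive values of polynomials*, arXiv:1704.01738.
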